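\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cP}{\mathcal P}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\eps}{\varepsilon}

\title[Components of real relative character varieties]{Connected components of real relative character varieties with loxodromic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M35; Secondary 22E46, 57K20}

\begin{document}

\begin{abstract}
We consider representations of the fundamental group of a bordered surface into a real simple Lie group, with loxodromic boundary holonomies of prescribed lengths. We prove that, apart from positive representations, each topological type contributes at most one connected component, and we determine which types do. For $SL_n(\RR)$ we find the exact number of components.
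\end{abstract}

\maketitle

\section{Introduction and Main Result}

Let $G$ be a simply connected real Lie group whose Lie algebra $\fg$ is simple, noncompact, and different from $\fsl_2(\RR)$ and $\fsl_2(\CC)$. Let $G=KAN$ be an Iwasawa decomposition, $\fa$ the Lie algebra of $A$, $r=\dim\fa$, $L$ the centralizer of $\fa$, and $P=LN$. The group $\Lambda=\pi_0(L)$ is the fundamental group of the flag manifold $G/P$. An element of $G$ is \emph{loxodromic} if it is conjugate to $l\exp\lambda$, where $l\in K\cap L$ and $\lambda$ lies in the open Weyl chamber. The vector $\lambda$ is its \emph{Jordan projection}. The class of $l$ in $\Lambda$, defined up to conjugation, is its \emph{sign}.

Let $S$ be a compact connected oriented surface of genus $g$ with $b\ge1$ boundary loops $c_1,\dots,c_b$, oriented as the boundary, and with Euler characteristic $\chi<0$. Given $z=(z_1,\dots,z_b)\in\Lambda^b$ and vectors $\lambda=(\lambda_1,\dots,\lambda_b)$ in the open Weyl chamber, denote by $R(z,\lambda)$ the space of homomorphisms $\rho\colon\pi_1(S)\to G$ such that each $\rho(c_j)$ is loxodromic with sign $z_j$ and Jordan projection $\lambda_j$. The signs record the topological type of the flat bundle together with its reduction to $P$ along $\partial S$. For split $\fg$ the sign and the Jordan projection determine a conjugacy class, so $R(z,\lambda)/G$ is a relative character variety. Since $\pi_1(S)$ is free, representations into any connected group with Lie algebra $\fg$ lift to $G$.

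Call a simple restricted root $\alpha$ \emph{real} if $\dim\fg_\alpha+\dim\fg_{2\alpha}=1$. Let $\Theta$ be the set of long simple roots if $\fg$ is split of type $B$, $C$ or $F$, and the set of real simple roots otherwise. By the tables of multiplicities, $\Theta\ne\varnothing$ exactly when $\fg$ has a positive structure in the sense of Guichard and Wienhard \cite{GW}. Then $G/P_\Theta$ carries a notion of positive tuples. The boundary components of the universal cover of $S$ are cyclically ordered, and $\rho\in R(z,\lambda)$ assigns to each of them an attracting flag. We call $\rho$ \emph{positive} if cyclically ordered tuples go to positive tuples in $G/P_\Theta$. If $\Theta=\varnothing$, no representation is positive. One has $|\Theta|=1$ exactly when $\fg$ is Hermitian of tube type. In this case there is a homomorphism $\mu$ of $\Lambda$ onto $2\mathbb Z$, unique up to sign.

For $PSL_2(\RR)$, Goldman \cite{G} proved that the components of the space of representations with hyperbolic boundary are classified by the relative Euler class. Other boundary conditions for this group were treated in \cite{Mo, KW, RY}. For closed surfaces, Hitchin \cite{H} found $3$ components for $PSL_n(\RR)$ with $n\ge3$ odd, and $6$ with $n\ge4$ even. Further groups were studied by means of Higgs bundles, and these results suggest that positivity accounts for all components that topological invariants do not detect (see \cite{ABC, BCG}). For bordered surfaces in higher rank, earlier work describes special components: the positive and maximal ones \cite{FG, GRW, KSZ} and some compact ones \cite{TT}. To our knowledge, the remaining components have not been classified, even for $SL_3(\RR)$ and general $S$.

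In this note we classify them for all groups, all bordered surfaces, and all loxodromic boundary data.

\begin{theorem}
The positive representations form an open and closed subset of $R(z,\lambda)$. Its complement is nonempty and connected, except in the following two cases, where it is empty:

\emph{(a)} $\fg$ is Hermitian of tube type and $|\mu(z_1)+\dots+\mu(z_b)|\ge2r|\chi|$;

\emph{(b)} $\fg=\fsl_3(\RR)$, $S$ is a pair of pants, all $z_j$ lie in the center $\{\pm1\}$ of $G$, and $z_1z_2z_3=-1$.

The same holds for the union of the spaces $R(z,\lambda)$ over all $\lambda$.
\end{theorem}

In particular, $R(z,\lambda)$ is connected whenever $\fg$ has no positive structure. We do not count the positive components in general. For $SL_n(\RR)$ they are known from \cite{FG}, and we get a complete answer.

\begin{theorem}
Let $n\ge3$, and let $\mathcal C_1,\dots,\mathcal C_b$ be conjugacy classes in $SL_n(\RR)$, each having real eigenvalues of distinct absolute values. Let $\sharp$ be the number of connected components of the space of $\rho\colon\pi_1(S)\to SL_n(\RR)$ with $\rho(c_j)\in\mathcal C_j$ for all $j$. If some $\mathcal C_j$ has eigenvalues of both signs, then $\sharp=1$. Otherwise:

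\emph{(a)} for odd $n$ one has $\sharp=3$, except that $\sharp=2$ if $n=3$ and $S$ is a pair of pants;

\emph{(b)} for even $n$ one has $\sharp=2^{2g+1}+2$ if the number of classes with positive eigenvalues is even, and $\sharp=2$ if it is odd.
\end{theorem}

To prove Theorem~1 we cut $S$ into a polygon and study polygons of flags, in the spirit of \cite{FG, Me}. Their components are governed by transvections over $\FF_2$. This mechanism was found for real double Bruhat cells in \cite{SSV, SSVZ, Z}. For groups of type $A$, the use of products in the universal cover as invariants appears in \cite{AS}.

\section{Proofs}

We begin with some structure theory. Let $\Pi=\{1,\dots,r\}$ index the simple restricted roots $\alpha_i$, and let $I\subseteq\Pi$ index the real ones, so that $\Theta\subseteq I$. Put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Let $W$ be the Weyl group, $s_i$ its generators, $w_0$ its longest element, and $h$ its Coxeter number. The group $\widetilde W=\operatorname{Norm}_G(\fa)/L^\circ$ is an extension of $W$ by $\Lambda$. Denote by $O\subset\widetilde W$ the preimage of $w_0$.

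Each $a\in G$ lies in $N\nu(a)N$ for a unique $\nu(a)\in\operatorname{Norm}_G(\fa)$. We write $[a]$ for the class of $\nu(a)$ in $\widetilde W$, and define $\delta(a)\in\fa$ by $\nu(a)\in K\exp\delta(a)$. One has $\nu(aa')=\nu(a)\nu(a')$ whenever the lengths of the two Bruhat cells add.

Let $N^-$ be opposite to $N$, and let $N_i^-\subseteq N^-$ be the root subgroup of $-\alpha_i$. Choose an $\fsl_2$-triple $(X_i,\alpha_i^\vee,Y_i)$ with $Y_i\in\fg_{-\alpha_i}$ and $Y_i-X_i\in\operatorname{Lie}K$. Put $\sigma_i=[\exp\frac\pi2(Y_i-X_i)]$ and $t_i=\sigma_i^2$. For $y\in N_i^-\setminus\{1\}$ we have $\delta(y)=\ell(y)\alpha_i^\vee$, and conjugation by $A$ shows that $\ell$ is the second coordinate in a decomposition $N_i^-\setminus\{1\}\cong(\text{sphere})\times\RR$. If $i\notin I$, the sphere is connected and $[y]=\sigma_i=\sigma_i^{-1}$. If $i\in I$, then $[\exp tY_i]=\sigma_i^{\operatorname{sgn}t}$ and $\ell(\exp tY_i)=\log|t|$. Moreover,
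\begin{equation}
t_i\sigma_jt_i^{-1}=\sigma_j^{(-1)^{a_{ij}}}\qquad(i\in I,\ j\in\Pi).
\end{equation}

By \cite{W}, the group $\Lambda$ has generators $t_i$, $i\in I$, and defining relations $t_it_jt_i^{-1}=t_j^{(-1)^{a_{ij}}}$. Hence $\Lambda/\Lambda_0\cong\FF_2^I$, where $\Lambda_0$ is the central subgroup of $\widetilde W$ generated by the $t_i^2$, and $t_i^2=1$ for $i\in I\setminus\Theta$. If $|\Theta|\ge2$, all $t_i^2$ with $i\in\Theta$ equal one element $-1$ of order two. It is nontrivial, because the relations hold if $t_j=1$ for $j\notin\Theta$, while the other generators have square $-1$, anticommute when adjacent, and commute otherwise.

If $|\Theta|=1$, say $\Theta=\{r\}$, then the center of $\operatorname{Lie}K$ lies in the sum of the long root spaces. So the nontrivial character $K\to\RR$ induces, after scaling, a homomorphism $\mu\colon\widetilde W\to\mathbb Z$ with $\mu(\sigma_r)=1$ and $\mu(\sigma_j)=0$ for $j\ne r$.

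Next we recall from \cite{GW} what we need about positivity, assuming $\Theta\ne\varnothing$. Let $L_\Theta\supseteq L$ be the Levi factor of $P_\Theta$, and $U\subseteq N^-$ the unipotent radical of the opposite parabolic subgroup. Let $o,\infty\in G/P_\Theta$ be the flags fixed by these two parabolic subgroups. For $i\in\Theta$, the irreducible $L_\Theta$-submodule of $\operatorname{Lie}U$ containing $Y_i$ has a sharp closed convex $L_\Theta^\circ$-invariant cone $C_i$ with nonempty interior, unique up to sign. For $\eps\in\{\pm1\}^\Theta$, let $\overline U^\eps$ be the semigroup generated by the sets $\exp(\eps_iC_i)$, and $U^\eps$ its interior. Then:

(P1) $U^\eps$ is a connected component of the set of $u\in U$ with $uo$ transverse to $o$. Its closure is $\overline U^\eps$, and $\overline U^\eps U^\eps\cup U^\eps\overline U^\eps\subseteq U^\eps$.

(P2) A tuple is positive if it is $G$-equivalent to $(o,u_1o,u_1u_2o,\dots,u_1\cdots u_ko,\infty)$ with all $u_s$ in the same $U^\eps$. This property is preserved by dihedral permutations and by passing to subtuples.

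By (P1), positivity is an open and closed condition on pairwise transverse tuples. Multiplication in $\overline U^\eps$ is a proper map, since the cones are sharp. Let $\kappa_i\colon N^-\to\RR$ be the character with $\kappa_i(\exp tY_i)=t$ that is trivial on the other $N_j^-$. Applying a regular one-parameter subgroup of $A$ to $v\in C_i$ and rescaling, we find $d\kappa_i(v)Y_i\in C_i$. So we may assume that $Y_i\in C_i$, and then $\eps_i\kappa_i>0$ on $U^\eps$.

Fix an ideal triangulation of $S$, that is, a system of disjoint arcs cutting $S$ into $2|\chi|$ hexagons. We call the hexagons \emph{triangles}, and their sides on $\partial S$ \emph{corners}. We choose the triangulation so that each triangle is bounded by three different arcs. The following lemma is of a known kind (cp.\ \cite{FG, GLW, GRW}); we prove it in the form that we need.

\begin{lemma}
A representation with loxodromic boundary is positive if and only if the four flags of any two adjacent triangles in the universal cover form a positive quadruple. Positivity is an open and closed condition on such representations.
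\end{lemma}

\begin{proof}
Suppose that a polygon made of triangles is positive, and attach one more triangle along a side. Move to $\infty$ the third vertex of the old triangle on this side. The ends of the side become $uo$ and $uvo$ with $v\in U^\eps$. If the quadruple is positive, the new vertex is $uv'o$, where $v=v'v''$ and $v',v''\in U^{\eps'}$. Since $v$ lies in both components, $U^{\eps'}=U^\eps$, and the larger polygon is positive. Induction gives the first claim, which implies openness.

For a boundary component $x$ of the universal cover, let $\gamma_x$ be the oriented generator of its stabilizer, and $x^\pm\in G/P_\Theta$ the attracting and repelling flags of $\rho(\gamma_x)$. Let $\rho$ be positive and $y\ne x$. Move $(x^-,x^+)$ to $(o,\infty)$. The other boundary components are linearly ordered so that $\gamma_x$ moves them upwards. For a suitable $\eps$ their flags increase in the order defined by $uo<uvo$, $v\in U^\eps$. The flags of $\gamma_x^{-s}y$ decrease to $x^-$. Those of $\gamma_y^{-s}x$, $s\ge1$, decrease to $y^-$ and stay above $y^+$. Since $y^-$ is transverse to $y^+$, we get $x^-<y^+<y^-$.

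Now let positive representations $\rho_n$ converge to $\rho$. We may assume that $x^\pm$ and $\eps$ do not depend on $n$. Choose a flag $F<x^-$. Then $(x^-,y_n^+,y_n^-,x^+,F)$ is positive by (P2). Move $(x^-,F)$ to $(o,\infty)$ and write $y_n^+=u_no$, $y_n^-=u_nv_no$, $x^+=u_nv_nw_no$. The product $u_nv_nw_n$ is constant, so along a subsequence the factors converge to elements $u,v,w$ of some $\overline U^{\eps'}$. Transversality of $y^+$ and $y^-$ gives $v\in U^{\eps'}$. Hence $vw\in U^{\eps'}$, and $y^+$ is transverse to $x^+$. Thus the attracting flags of $\rho$ are pairwise transverse, and $\rho$ is positive.
\end{proof}

We now turn to polygons of flags. Let $\cP_m$ be the space of tuples $F=(F_1,\dots,F_m)$ in $G/P$ such that $F_1=P$, $F_m$ is the flag fixed by $LN^-$, and consecutive flags are transverse. Choose $\varphi_s\in G$ with $\varphi_sP=F_s$ and $\varphi_1=\varphi_{m+1}=1$. The product
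$$
\nu(F)=\nu(\varphi_1^{-1}\varphi_2)\cdots\nu(\varphi_m^{-1}\varphi_{m+1})
$$
does not depend on this choice. It defines a locally constant class $[F]\in\widetilde W$ and a vector $\delta(F)\in\fa$.

Split $\Pi$ into two sets of pairwise nonadjacent nodes. Let $(i_1,\dots,i_d)$ be the word made of $h(m-2)$ blocks that list these two sets alternately. By a classical theorem of Steinberg, it is a concatenation of $m-2$ reduced words for $w_0$. Given $y_p\in N^-_{i_p}\setminus\{1\}$, $1\le p\le d$, let $u_s$ be the product of the $y_p$ over the $s$th reduced word, and put $F_{s+1}=u_1\cdots u_sP$. This parametrizes a dense open subset of $\cP_m$, which we call the \emph{chart}. It consists of the polygons for which all flags of the gallery of type $(i_1,\dots,i_d)$ through $F_1,\dots,F_{m-1}$ are transverse to $F_m$. On the chart $\nu(F)=\nu(y_1)\cdots\nu(y_d)$. In particular,
\begin{equation}
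\delta(F)=\sum_p\ell(y_p)\beta_p,\qquad\beta_p=s_{i_d}\cdots s_{i_{p+1}}\alpha_{i_p}^\vee,
\end{equation}
and the vectors $\beta_p$ span $\fa$.

Let $J=\{p:i_p\in I\}$. The connected components of the chart, or \emph{chambers}, are indexed by \emph{sign vectors} $x\in\FF_2^J$, where $x_p=1$ if $y_p=\exp tY_{i_p}$ with $t<0$. On the chamber of $x$ the class $[F]$ equals the \emph{product}
$$
\varpi(x)=\prod_{p=1}^d\sigma_{i_p}^{(-1)^{x_p}}\qquad(x_p=0\text{ for }p\notin J).
$$
A \emph{brick} is a pair $B=(p,q)$ of consecutive positions of one letter $i\in I$. It is a \emph{$\Theta$-brick} if $i\in\Theta$. With $e_p$ the standard basis of $\FF_2^J$, put
$$
f_B(x)=x_p+x_q,\qquad v_B=e_p+e_q+\sum_{p<s<q,\ s\in J}a_{ii_s}e_s,\qquad\tau_B(x)=x+f_B(x)v_B.
$$
By (1), adding $v_B$ conjugates the inner factors of $\varpi(x)$ by $t_i$, and therefore
\begin{equation}
\varpi(x+v_B)=\begin{cases}\varpi(x)&\text{if }f_B(x)=1,\\ \varpi(x)t_i^{\pm2}&\text{if }f_B(x)=0.\end{cases}
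\end{equation}
We call $x$ \emph{thin} if $\Theta\ne\varnothing$ and $f_B(x)=0$ for all $\Theta$-bricks, and \emph{thick} otherwise. The same words apply to the polygons in the chamber of $x$.

\begin{lemma}
Thin polygons are positive. For $m=3$, thick polygons are not positive.
\end{lemma}

\begin{proof}
In a thin polygon each letter $i\in\Theta$ has a constant sign $\eps_i$. So each $y_p$ lies in $\overline U^\eps$ or in $L_\Theta^\circ$, which normalizes $\overline U^\eps$. The increments in (P2) then lie in $\overline U^\eps$, and by transversality in $U^\eps$. For $m=3$, if a letter $i\in\Theta$ occurs with both signs, then $\kappa_i(u_1)$ vanishes at some point of the chamber. This point is not positive, and the chamber is connected.
\end{proof}

\begin{lemma}
The map $x\mapsto\varpi(x)\Lambda_0$ is onto the quotient by $\Lambda_0$ of the preimage of $w_0^{m-2}$ in $\widetilde W$. Its fibers are the cosets of the span $V$ of the vectors $v_B$.
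\end{lemma}

\begin{proof}
Changing $x_p$ multiplies $\varpi(x)$ on the left by $t_{i_p}^{\pm1}$ conjugated by the preceding factors. Since $\widetilde W$ acts on $\Lambda/\Lambda_0$ through $W$, the map is affine. By (1), the first occurrences of the letters of $I$ give a triangular basis of $\Lambda/\Lambda_0$, so the map is onto. The $|J|-|I|$ vectors $v_B$ are linearly independent, and they lie in the kernel by (3).
\end{proof}

We shall use the following result of \cite[Theorem~6.2]{SSVZ}, in the form given in \cite[Section~2]{S}. Let $\Omega$ be an alternating form on an $\FF_2$-space, and $\mathcal B$ a linearly independent set. Join $v,v'\in\mathcal B$ by an edge if $\Omega(v,v')=1$. A \emph{basic move} replaces $v$ by $v+v'$ for an adjacent $v'$. It does not change the group generated by the transvections $x\mapsto x+\Omega(x,v)v$, $v\in\mathcal B$.

\begin{theorem}
Suppose that the graph $\mathcal B$ is connected and has an induced subgraph that basic moves turn into $E_6$. Then in any nontrivial coset of the span of $\mathcal B$, the points that are not fixed form exactly two orbits. They are separated by a function $Q$ with $Q(x+v)=Q(x)+1+\Omega(x,v)$ for $v\in\mathcal B$.
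\end{theorem}

\begin{lemma}
Let $m\ge4$ be even. Any two thick sign vectors with the same product lie in one orbit of the group generated by the $\tau_B$. If $\fg=\fsl_3(\RR)$ and $m=4$, then thin vectors have product $-1$, and the products of thick vectors are all the other elements of $\Lambda$.
\end{lemma}

\begin{proof}
There is nothing to prove if $\Theta=\varnothing$. Otherwise write $V=V'\oplus V''$, where $V'$ is spanned by the $v_B$ of $\Theta$-bricks and $V''$ by the remaining ones. The pairing $\Omega(v_B,v_{B'})=f_B(v_{B'})$ is alternating on $V'$ and on $V''$. In each of these two families, two bricks are adjacent if they share an end, or if they interlace and their letters are adjacent. Both graphs are connected. Given a thick vector and a $\Theta$-brick $B$, we can therefore achieve $f_B=1$ by transvections of $\Theta$-bricks: start at the nearest $\Theta$-brick $B'$ with $f_{B'}=1$, and apply them along a shortest path to $B$.

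We first remove $V''$, by the gluing argument of \cite[Theorem~3]{GSV} (see also \cite{S}). Suppose $V''\ne0$. The functions $f_B$ of $\Theta$-bricks vanish on $V''$, so the transvections of $\Theta$-bricks commute with translations by $V''$. Let $E$ be the set of $v\in V''$ such that $x$ and $x+v$ lie in one orbit for every thick $x$. It is a subspace invariant under all $\tau_B$ with $v_B\in V''$. Choose such a brick $B$ and a $\Theta$-brick $B'$ with $f_B(v_{B'})=1$. To show that $v_B\in E$, we may assume $f_{B'}(x)=1$. Then $x+v_B$ equals $\tau_B(x)$ if $f_B(x)=1$, and $\tau_{B'}\tau_B\tau_{B'}(x)$ if $f_B(x)=0$. So $v_B\in E$, and $E=V''$ by connectivity.

By Lemma~3 it remains to compare two thick vectors in one coset of $V'$. If $|\Theta|=1$, the transvections of $\Theta$-bricks interchange consecutive signs of the letter $r$. The sum of these signs is $\mu(\varpi(x))$, and the signs determine a vector within its coset. So we are done.

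Let $|\Theta|\ge2$. By (3), on a coset $x+V'$ the product equals $\varpi(x)(-1)^Q$ with $Q$ as in Theorem~3. Here we regard the coset as a nontrivial coset in $V'\oplus\FF_2\hat x$, with $\Omega(\hat x,v_B)=f_B(x)$. Two adjacent letters of $\Theta$ form an alternating subword of length $h(m-2)$. Its bricks, ordered by their left ends, give vectors $v_1,v_2,\dots$, with $v_s$ adjacent to $v_t$ exactly when $|s-t|\in\{1,2\}$. If $h(m-2)\ge8$, apply the following basic moves. Add $v_1$ to $v_2$, add $v_6$ to $v_5$, and add to $v_3$ successively $v_1$, $v_1+v_2$, $v_5+v_6$, $v_6$, $v_4$. We get the chain $v_1,\ v_1+v_2,\ v_4,\ v_6,\ v_5+v_6$ with $v_2+v_3+v_4+v_5$ attached to $v_4$. This is $E_6$, so Theorem~3 applies.

The only case left is $\fsl_3(\RR)$ with $m=4$. Adding $v_3$ to $v_2$ gives a star with center $v_3$. On a coset, the three functions $\Omega(\cdot,v)$ of its leaves differ by constants. Suppose first that they coincide. Then the points where they equal $1$ lie in one orbit, and the central transvection moves there every other point that is not fixed. Suppose now that they do not coincide. Then there are no fixed points, and the points where two of the functions equal $1$ lie in at most two orbits. Every other point is moved there by the central transvection, preceded if necessary by that of the third leaf. In both cases $Q$ takes both values on the coset. Finally, $\widetilde W$ is the binary octahedral group, in which $(\sigma_1^{\pm1}\sigma_2^{\pm1})^3=-1$. So the thin vectors have product $-1$ and lie in a single coset, and all the claims follow.
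\end{proof}

\begin{lemma}
Let $m\ge4$ be even, $\zeta\in\Lambda$, and let $\fb\subseteq\fa$ be a nonempty affine subspace. The thick polygons in $\{F\in\cP_m:[F]=\zeta,\ \delta(F)\in\fb\}$ lie in one path component of this set.
\end{lemma}

\begin{proof}
By (2), the condition $\delta(F)\in\fb$ cuts out a nonempty path connected part of each chamber. By Lemma~4 it suffices to join the chambers of $x$ and $x+v_B$ when $f_B(x)=1$. Let $B=(p,q)$ have letter $i$. This letter occurs at least three times, so some brick $(p',q')$ shares exactly one end with $B$. The vector $\beta_{p'}+\beta_{q'}$ is a linear combination of the $\beta_s$ with $p'<s<q'$. Hence we can arrange $\ell(y_p)=\ell(y_q)$ without changing $\delta(F)$. Then $y_p=\exp(Y_i/\eps_0)$ and $y_q=y_p^{-1}$ for some real $\eps_0\ne0$.

In the image of $SL_2(\RR)$ in the adjoint group given by the $i$th triple, we have
$$
\exp(Y_i/\eps)=k_\eps a_\eps,\qquad k_\eps=\begin{pmatrix}\eps&-1\\1&0\end{pmatrix},\quad a_\eps=\begin{pmatrix}1/\eps&1\\0&\eps\end{pmatrix}.
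$$
The element $a_\eps$ fixes the flag $P$. It normalizes $N_j^-$ for $j\ne i$, since $X_i$ commutes with $N_j^-$. For $p<s<q$ put $y'_s=a_{\eps_0}y_sa_{\eps_0}^{-1}$. Consider the curve
$$
y_p(\eps)=k_\eps a_\eps,\qquad y_s(\eps)=a_\eps^{-1}y'_sa_\eps,\qquad y_q(\eps)=a_\eps^{-1}k_\eps^{-1},
$$
with the other coordinates fixed. Its gallery is obtained by using the steps $k_\eps,y'_{p+1},\dots,y'_{q-1},k_\eps^{-1}$ instead of $y_p,\dots,y_q$. So it extends to $\eps=0$ as a gallery of the same type. The product of all the steps stays in the closed subgroup $N^-$, so we get a path in $\cP_m$. Since $\nu(k_\eps)$ does not depend on $\eps$, the vector $\delta(F)$ is constant along the path. At $\eps=-\eps_0$ the sign vector is $x+v_B$.
\end{proof}

Now we return to the surface and fix $z$ and $\lambda$. Choose $z_c\in\Lambda$ for each corner $c$ so that their product along $c_j$ is $z_j$. A \emph{cocycle} assigns $g_e\in G$ to each oriented arc $e$ and $p_c\in P$ to each corner $c$. We require that reversing an arc inverts $g_e$, that the product around each triangle is $1$, that $[p_c]=z_c$, and that the sum of the $\delta(p_c)$ along $c_j$ is $\lambda_j$. The holonomy of a cocycle lies in $R(z,\lambda)$, and $P$ is the attracting flag at each end of an arc. Conversely, choosing frames of the attracting flags at these points, we see that every $\rho\in R(z,\lambda)$ is conjugate to the holonomy of a cocycle, which can be taken to depend continuously on $\rho$ locally. Since $G$ is connected, conjugation preserves components.

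A \emph{tree} is a set $\Gamma$ of arcs that forms a spanning tree of the dual graph. Every arc belongs to some tree. The arcs outside $\Gamma$ cut $S$ into a polygon with $m=2-2\chi$ sides. Reading a cocycle around it gives a relation $g_1p_1\cdots g_mp_m=1$, where each $p_s$ is a product of some $p_c$. Suppose that all $g_s$ lie in $Pw_0P$. Then a unique element of $N$ moves the flags $F_s=g_1p_1\cdots g_{s-1}p_{s-1}P$ to a point $F\in\cP_m$, the \emph{$\Gamma$-polygon} of the cocycle, and $\nu(F)=\prod\nu(g_s)\nu(p_s)$. For each $\Gamma$ we fix the numbering of the sides so that $F_m,F_1,F_2$ are the vertices of a triangle. In the same way each triangle gives a point of $\cP_3$.

A \emph{labeling} $\omega$ assigns $\omega_e\in O$ to each oriented arc, with reversal giving the inverse. A cocycle has labeling $\omega$ if $[g_e]=\omega_e$ for all $e$. Multiplying the labels and the $z_c$ around a triangle $T$, or around the polygon of $\Gamma$, gives classes $\zeta_T(\omega)\in O$ and $\zeta_\Gamma(\omega)\in\Lambda$. The latter does not depend on the labels on $\Gamma$.

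\begin{lemma}
\emph{(a)} The cocycles with $[g_e]=\omega_e$ for all $e\notin\Gamma$ form a trivial bundle with path connected fiber over $\{F\in\cP_m:[F]=\zeta_\Gamma(\omega),\ \delta(F)\in\fb\}$, for some nonempty affine subspace $\fb\subseteq\fa$.

\emph{(b)} Given for each triangle $T$ a chamber in $\cP_3$ with product $\zeta_T(\omega)$, there is a cocycle with labeling $\omega$ whose triangles lie in these chambers.
\end{lemma}

\begin{proof}
Let $F\in\cP_m$, $g_s\in Pw_0P$ and $l_s\in L$ satisfy $\prod\nu(g_s)l_s=\nu(F)$. We claim that there are unique $p_s\in l_sN$ with $\prod g_sp_s=1$ and with polygon $F$. Indeed, we need frames $\varphi_s$ of $F_s$ with $\varphi_1=\varphi_{m+1}\in N$ and $\varphi_sg_sp_s=\varphi_{s+1}$. The group $N$ acts simply transitively on the flags transverse to $P$. So the coset $\varphi_sN$ contains a unique $\varphi_s$ with $\varphi_sg_sP=F_{s+1}$, and then $\varphi_{s+1}N=\varphi_sg_sl_sN$ is determined. The equation on $\nu(F)$ says exactly that $\varphi_{m+1}N=N$.

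(a) The elements $g_e$, $e\in\Gamma$, are determined by the rest of the cocycle. Ignore for a moment the conditions involving $\lambda$. By the claim, the cocycles are freely parametrized by $F$ with $[F]=\zeta_\Gamma(\omega)$, the $g_e$ with $e\notin\Gamma$, the elements $l_1,\dots,l_{m-1}$, and the factorizations of the $p_s$. All parameters except $F$ range over a product of copies of $\fa$ and a connected manifold. The conditions involving $\lambda$ form a consistent system of linear equations on these copies of $\fa$ and on $\delta(F)$.

(b) Choose the $g_e$ with the given labels, and the $\nu(p_c)$ with the given classes and sums. By (2), each given chamber contains a polygon with the required value of $\delta$. In each triangle, correct one $\nu(p_c)$ by an element of $(K\cap L)^\circ$, and apply the claim with $m=3$.
\end{proof}

Call a cocycle, or its holonomy, \emph{generic} if all $g_e$ lie in $Pw_0P$ and all its $\Gamma$-polygons lie in the chart.

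\begin{lemma}
Generic representations are dense in $R(z,\lambda)$. So are the points at which the map sending $\rho$ to the Jordan projections of the $\rho(c_j)$ is a submersion.
\end{lemma}

\begin{proof}
Let $\fz=H^0(S,\fg)$ be the centralizer of $\rho$ in $\fg$. It centralizes a loxodromic element, so it consists of semisimple elements. By Poincar\'e duality, the annihilator of the image of $H^1(S,\fg)\to H^1(\partial S,\fg)$ is the image of $\fz$. Hence the Jordan projections define a submersion at $\rho$ unless $\fz$ contains a nonzero hyperbolic element.

We first show that $\fz=0$ on a dense subset of $R(z,\lambda)$ (cp.\ \cite{KP} for closed surfaces). Otherwise $\fz$ has constant positive dimension on some open subset. Let $\rho$ lie in this subset, $0\ne X\in\fz$, and let $u\in H^1(S,\fg)$ be tangent to a smooth curve in $R(z,\lambda)$ through $\rho$. Then $X$ extends smoothly along the curve, and differentiation gives $[X,u]=0$. Note that every nonzero module has nonzero $H^1$, since $\chi<0$.

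If $X$ can be chosen hyperbolic, let $u$ be a cohomologically nontrivial cocycle with values in the top eigenspace of $\operatorname{ad}X$. This eigenspace is an abelian subalgebra, so $\exp(su)\rho$ is a curve of representations. It lies in $R(z,\lambda)$, since conjugation by $\exp\RR X$ contracts it to $\rho$. But $[X,u]$ is a nonzero multiple of $u$, a contradiction. If $X$ cannot be chosen hyperbolic, then $R(z,\lambda)$ is smooth at $\rho$. Since Jordan projections are conjugation invariant, $\operatorname{ad}X$ maps $H^1(S,\fg)$ to tangent vectors, and hence has square zero on $H^1(S,\fg)$. This is impossible, as it acts there semisimply and nontrivially.

So let $\fz=0$. Then $\rho\mapsto(\rho(c_j))$ is transverse to the product of the conjugacy classes. Let $G_\CC$ be the simply connected group with Lie algebra $\fg\otimes\CC$. Each component of $L$ has Zariski dense image in the connected group $L_\CC$. After a perturbation in $R(z,\lambda)$ we may therefore assume that the $\rho(c_j)$ are regular semisimple in $G_\CC$. Let $\mathcal V$ be the variety of representations into $G_\CC$ with $c_j$ in the same classes $\mathcal C_j$. It is smooth at $\rho$, and the real deformations of $\rho$ with fixed classes form a totally real submanifold of full dimension. It suffices to prove that $\mathcal V$ is irreducible and that each condition of genericity holds on a nonempty Zariski open subset of $\mathcal V$.

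Irreducibility follows from a standard point count (cp.\ \cite{GLT}). All components of $\mathcal V$ have dimension at least $d_0=(2g-1)\dim G_\CC+\sum\dim\mathcal C_j$. Spread out and reduce to a finite field $\FF_q$ of large characteristic. Each $\mathcal C_j(\FF_q)$ is a single conjugacy class, and the Frobenius formula gives
$$
|\mathcal V(\FF_q)|=|G_\CC(\FF_q)|^{2g-1}\prod_j|\mathcal C_j(\FF_q)|\sum_\psi\frac{\psi(\mathcal C_1)\cdots\psi(\mathcal C_b)}{\psi(1)^{|\chi|}},
$$
where $\psi$ runs over the irreducible characters. Character values at regular semisimple elements are bounded independently of $q$ \cite[Theorem~5.4]{GM}. For a simple factor with Coxeter number $h'$ and $s>2/h'$, one has $\sum\psi(1)^{-s}\to1$ as $q\to\infty$ \cite[Theorem~1.1]{LS}. Our assumption on $\fg$ gives $h'\ge3$, so $|\mathcal V(\FF_q)|\sim q^{d_0}$. By the Lang--Weil estimate, $\mathcal V$ is irreducible.

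Finally, choose a Borel subgroup in $P_\CC$ and a maximal torus in its intersection with $L_\CC$. Represent each $\mathcal C_j$ by an element of this torus that is $L_\CC$-conjugate to the element $l\exp\lambda_j$ representing $\rho(c_j)$. This attaches to each boundary component a Borel flag, algebraic on $\mathcal V$, whose image in $G_\CC/P_\CC$ extends the attracting flag. So genericity is a Zariski open condition. The claim in the proof of Lemma~6 holds for $G_\CC$ and its Borel subgroup. There are no signs over $\CC$, and for any reduced words $\nu$ maps the chart onto a coset of the torus. We therefore get points of $\mathcal V$ at which all $g_e$ lie in the big cell, and points at which a given $\Gamma$-polygon of Borel flags lies in the chart of any given reduced words. Take the words obtained by replacing each $s_i$ with a reduced word for the corresponding element of the absolute Weyl group, and appending to each the longest element for $L_\CC$. For these words, the image of the Borel chart lies in the complexification of our chart.
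\end{proof}

We can now prove the main theorem in all cases but two.

\begin{proof}[Proof of Theorem 1]
The first claim is contained in Lemma~1. Call $(\Gamma,\omega)$ \emph{admissible} if $\zeta_\Gamma(\omega)$ is the product of a thick sign vector. By Lemmas~5 and~6(a), cocycles that agree with $\omega$ outside $\Gamma$ and have a thick $\Gamma$-polygon then exist, and their holonomies lie in one component $R(\Gamma,\omega)$ of $R(z,\lambda)$.

If $\Theta=\varnothing$, then $\Lambda$ is trivial, there is only one labeling, and all sign vectors are thick. So $R(z,\lambda)$ is nonempty and connected by Lemma~7. From now on let $\Theta\ne\varnothing$.

The first reduced word contains a $\Theta$-brick $B$. As in the proof of Lemma~4, the orbit of any thick vector contains a vector with $f_B=1$. By Lemma~2, an admissible $(\Gamma,\omega)$ thus has a cocycle in which the triangle $F_m,F_1,F_2$ is not positive. Hence $R(\Gamma,\omega)$ contains no positive representation. Conversely, a generic nonpositive representation has a nonpositive quadruple around some arc, by Lemma~1. For a tree $\Gamma$ containing this arc, the $\Gamma$-polygon is thick by Lemma~2. In view of Lemma~7, we have to show that all the components $R(\Gamma,\omega)$ coincide, and to decide when admissible pairs exist.

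Call $\omega$ \emph{good} if it is the labeling of a generic cocycle all of whose $\Gamma$-polygons are thick. In this case $R(\Gamma,\omega)$ does not depend on $\Gamma$. Let $D\subseteq O$ be the set of products of all sign vectors for $m=3$, and $D^*$ the set of products of the thick ones. Call $\omega$ \emph{realized} if $\zeta_T(\omega)\in D$ for all $T$. A nonpositive triangle makes every $\Gamma$-polygon nonpositive, and it survives small perturbations. So Lemmas~2, 6 and~7 give the following.

(G1) If $(\Gamma,\omega)$ is admissible, then $\omega$ agrees outside $\Gamma$ with a good labeling.

(G2) If $\omega$ is realized and some $\zeta_T(\omega)$ lies in $D^*$, then $\omega$ is good.

(G3) If $\omega$ is realized, consider the trees $\Gamma$ for which $\zeta_\Gamma(\omega)$ is not the product of a thin vector. They are admissible with $\omega$ and give the same component. If all trees are of this kind, then $\omega$ is good.

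By (G1) we may fix $\Gamma$. Since the $t_i$ generate $\Lambda$ and each arc lies in some tree, connectedness and nonemptiness follow from the property below.

$(*)$ Let the labels outside $\Gamma$, an arc $e\notin\Gamma$, and $t=t_i^{\pm1}$ be given. Then the labels on $\Gamma$ can be chosen so that both $\omega$ and the labeling $\omega'$ obtained by replacing $\omega_e$ with $\omega_et$ are good.

Let $T$ and $T'$ be the triangles adjacent to $e$. The class of a triangle is a bijective function of the label of any one of its sides. So, labeling $\Gamma$ from the leaves towards a chosen root, we can prescribe the classes of all triangles except the root.

\emph{The case $|\Theta|=1$.} Put $M=\sum\mu(z_j)$. For every labeling, $M=\mu(\zeta_\Gamma)=\sum_{T''}\mu(\zeta_{T''})$, where $T''$ runs over all triangles. The word of the $\Gamma$-polygon contains the letter $r$ exactly $2r|\chi|$ times. So a sign vector is thick if and only if $|\mu(\varpi(x))|<2r|\chi|$. If $|M|\ge2r|\chi|$, there are no admissible pairs, which is case~(a). Otherwise all realized labelings are good by (G3).

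We claim that $D=\{\zeta\in O:|\mu(\zeta)|\le r\}$. Indeed, for such a $\zeta$ Lemma~3 gives $x$ with $\varpi(x)\in\zeta\Lambda_0$. Adding vectors $v_B$ of $\Theta$-bricks, we can change any even number of the $r$ signs of the letter $r$. Since $\mu$ maps $\Lambda_0$ isomorphically onto $4\mathbb Z$, we can achieve $\varpi(x)=\zeta$.

Passing from $\omega$ to $\omega'$ either preserves the values of $\mu$ on the triangles, or adds $2$ on one of $T,T'$ and subtracts $2$ on the other. Since $M$ is even and $|M|\le2r|\chi|-2$, we can distribute $M$ among the triangles so that all values lie in $\{-r,-r+2,\dots,r\}$ before and after the change. This proves $(*)$.

\emph{The case $|\Theta|\ge2$, $\fg\ne\fsl_3(\RR)$.} Here $h\ge4$, so the word for $m=3$ has two adjacent $\Theta$-bricks. Hence the function $f_B$ of one of them takes both values on each coset of $V$. By (3) and Lemma~3, $D=O$, and $D^*$ meets each pair $\{\zeta,-\zeta\}$. There are also two nonadjacent $\Theta$-bricks $B,B'$. If $|\Theta|\ge3$, take bricks of nonadjacent letters. If $|\Theta|=2$, then $h\ge6$, and we take the first and the fourth brick of the alternating subword. If $f_B(x)=1$ and $f_{B'}(x)=0$, then $x$ and $x+v_{B'}$ are thick and have opposite products. Thus $|D^*|>|O|/2$. So the label on a side of $T$ belonging to $\Gamma$ can be chosen so that both $\zeta_T(\omega)$ and $\zeta_T(\omega')$ lie in $D^*$. Now $(*)$ follows from (G2).

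\emph{The case $\fg=\fsl_3(\RR)$.} In the unit quaternions we have $\sigma_1=(1+\qi)/\sqrt2$, $\sigma_2=(1+\qk)/\sqrt2$ and $\Lambda=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$. Put $\eta=(1+\qj)/\sqrt2$. Then $O$ consists of two \emph{halves}
$$
O_1=\{\eta^a:a\text{ odd}\},\qquad O_2=\{\eta^a\qi:a\text{ odd}\},
$$
each with four elements. Computing the products $\sigma_1^{\pm1}\sigma_2^{\pm1}\sigma_1^{\pm1}$, we find $D^*=\{\eta,\eta^{-1}\}$ and $D=D^*\cup O_2$. These conditions involve only the real part, so they do not depend on the initial vertex of a triangle.

Suppose $\chi\le-2$, so that there are at least four triangles. Take as the root a triangle different from $T,T'$ that is adjacent in $\Gamma$ to one of them, say $T$, and label the arc between the root and $T$ last. Give a fourth triangle a class in $D^*$, and keep all classes in $D$ for both $\omega$ and $\omega'$. The last requirement excludes at most four of the eight labels for $T$ or $T'$, and two for any other triangle. So at most six labels are excluded at the last step, and $(*)$ holds. The two surfaces with $\chi=-1$ are treated in Lemma~8 below.

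It remains to let $\lambda$ vary. The nonpositive parts of the spaces $R(z,\lambda)$ are either all empty, or all nonempty and connected. In the latter case, by Lemma~7, each contains a point through which the projection to $\lambda$ has a local section. Hence their union is connected.
\end{proof}

\begin{lemma}
Let $\fg=\fsl_3(\RR)$ and $\chi=-1$. Then all the components $R(\Gamma,\omega)$ coincide. Admissible pairs exist, except in case \emph{(b)} of Theorem~1.
\end{lemma}

\begin{proof}
There are two triangles $T,T'$, both with sides $e_1,e_2,e_3$. Write $\omega_s$, $\zeta_s$ and $R_s$ for the label of $e_s$, and for the class and the component given by the tree $\{e_s\}$. By Lemma~4, this tree is admissible if and only if $\zeta_s\ne-1$. So, by (G3), all admissible trees of a realized labeling give the same component. We call two admissible pairs $(\omega_1,\omega_2)$ \emph{equivalent} if they give the same $R_3$. By (G1) we have to show that all admissible pairs are equivalent. The cyclic group $H=\langle\eta\rangle$ has index two in the group $\Lambda\cup O$, and $\zeta_s\equiv\zeta_T\zeta_{T'}\equiv z_1\cdots z_b$ modulo $H$.

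Suppose $z_1\cdots z_b\notin H$. Then all pairs are admissible. Exactly one triangle has its class in $O_1$, and the labeling is good if this class is $\eta^{\pm1}$. We can choose $\omega_3$ so that $\zeta_T=\eta^{\pm1}$ both before and after replacing $\omega_1$ by $\omega_1\qj$. Starting from such a labeling, we can also move $\omega_1$ to the other half so that $\zeta_{T'}=\eta$. Thus all values of $\omega_1$ are equivalent, and the same is true for $\omega_2$.

Now let $z_1\cdots z_b\in H$. An admissible pair has $\zeta_3\in\{1,\pm\qj\}=D^*D^*$, so we can choose $\omega_3$ to put both triangle classes in $D^*$. If we then move one label to any element of the other half, both classes move to $O_2$, and the labeling remains realized. This proves:

$(\dagger)$ two admissible pairs are equivalent if they differ in one label only, and its two values lie in different halves.

We choose $z_c=1$ for all corners but one on each boundary component. Changing all frames along $c_j$ by an element of $L$ whose class commutes with $z_j$ takes cocycles to cocycles, and conjugates the holonomy. We call this a \emph{gauge change}.

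For the pair of pants, let $e_1,e_2$ go from the first boundary component to the other two. Then $\zeta_3=z_1z_2'z_3'$ with $z_2'=\omega_1z_2\omega_1^{-1}$ and $z_3'=\omega_2z_3\omega_2^{-1}$. The elements $z_2',z_3'$ are determined up to sign. If $\zeta_3=\pm\qj$, all pairs are admissible, and they are equivalent by $(\dagger)$. Otherwise the admissible pairs are those with $z_1z_2'z_3'=1$. They exist unless all $z_j$ are central with product $-1$. Pairs with the same $(z_2',z_3')$ differ by gauge changes along $c_2$ and $c_3$. The only other possible solution is $(-z_2',-z_3')$, and it occurs only if $z_2',z_3'$ are both noncentral. It is obtained by a gauge change along $c_1$: conjugate by $z_1$ if $z_1$ is noncentral, and by an element anticommuting with $z_2'$ otherwise.

For the one-holed torus, $\zeta_T=\omega_1\omega_2\omega_3$ and $\zeta_{T'}=z_1\omega_1^{-1}\omega_2^{-1}\omega_3^{-1}$. Hence
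$$
\zeta_3=z_1\omega_1^{-1}\omega_2^{-1}\omega_1\omega_2,\qquad\zeta_2=\omega_3^{-1}z_1\omega_1^{-1}\omega_3\omega_1.
$$
For the pairs $(\eta^a,\eta^{a'})$, $(\eta^a,\eta^{a'}\qi)$, $(\eta^a\qi,\eta^{a'})$, $(\eta^a\qi,\eta^{a'}\qi)$, the element $z_1^{-1}\zeta_3$ equals $1$, $\eta^{-2a}$, $\eta^{2a'}$, $\eta^{2a-2a'}$, respectively. Call the pairs of the second and third kinds \emph{mixed}. Up to conjugation, $z_1$ is $1$, $-1$ or $\qj$. Congruences below are modulo $4$.

If $z_1=1$, all pairs outside $O_2\times O_2$ are admissible, and $(\dagger)$ suffices.

If $z_1=-1$, the admissible pairs are the mixed ones and the pairs $(\eta^a\qi,\eta^{a'}\qi)$ with $a-a'\equiv2$. By $(\dagger)$ they form at most two classes, represented by pairs of the latter kind with $a\equiv1$ and $a\equiv3$. The gauge change by $\qi$ interchanges them.

If $z_1=\qj$, the only inadmissible pairs are $(\eta^a,\eta^{a'}\qi)$ with $a\equiv3$ and $(\eta^a\qi,\eta^{a'})$ with $a'\equiv1$. By $(\dagger)$, all admissible pairs are equivalent to those in $O_2\times O_2$, and hence to each other, except possibly $(\eta^a,\eta^{a'})$ with $a\equiv3$, $a'\equiv1$. For such a pair take $\omega_3=\eta^{1-a-a'}$, so that both triangle classes equal $\eta$. Move $\omega_1$ to $O_2$. The new labeling is realized, has the same $R_1$, and has $\zeta_2=\eta^{2a+2a'}=1$. So the original component equals $R_2$. Now change $\omega_2$ to put both triangle classes in $D^*$. This forces $\omega_2\in O_2$, and we have reached $O_2\times O_2$.
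\end{proof}

This completes the proof of Theorem~1, and we can carry out the count for $SL_n(\RR)$.

\begin{proof}[Proof of Theorem 2]
Here $G$ is the double cover of $SL_n(\RR)$, and $\Lambda$ is the preimage of the group of diagonal matrices with entries $\pm1$. The class $\mathcal C_j$ determines $\lambda_j$ and the pair $\pm z_j$. Our space is the union of the images of the spaces $R(z,\lambda)$ over all choices of signs. Changing the lift of a representation changes an even number of the $z_j$ to $-z_j$, and every such change occurs. By (1), $z_j$ is conjugate to $-z_j$ exactly when $\mathcal C_j$ has eigenvalues of both signs. If this happens for some $j$, Theorem~1 shows that the nonpositive representations form one component. Otherwise they form two components, distinguished by $z_1\cdots z_b$, and one of these is absent if $n=3$ and $S$ is a pair of pants.

By \cite{FG}, each boundary holonomy of a positive representation has eigenvalues of one sign. Moreover, the positive framed $PGL_n(\RR)$-local systems form a cell with coordinates in which $\lambda$ is a linear map. This map is onto, because it is a submersion at an irreducible Fuchsian representation (see the proof of Lemma~7). So the positive representations into $PSL_n(\RR)$ with given $\lambda$ form the product of $PGL_n(\RR)$ and an affine space. This gives one component for odd $n$ and two for even $n$.

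For even $n$ it remains to count the lifts to $SL_n(\RR)$. Different lifts lie in different components, since conjugation by a loop in $PSL_n(\RR)$ lifts to a loop. The signs of the boundary eigenvalues of the lifts are the same as for a Fuchsian representation lifted to $SL_2(\RR)$. There the number of boundary loops with positive trace is even, and each such distribution of signs occurs for $2^{2g}$ lifts. So we get $2^{2g+1}$ positive components or none, as stated.
\end{proof}

\begin{thebibliography}{SSVZ}

\bibitem[AS]{AS} E.~Alves and N.~Saldanha, \emph{On the homotopy type of intersections of two real Bruhat cells}, Int. Math. Res. Not. (2023).

\bibitem[ABC]{ABC} M.~Aparicio-Arroyo, S.~Bradlow, B.~Collier, O.~Garc\'{\i}a-Prada, P.~Gothen, and A.~Oliveira, \emph{$SO(p,q)$-Higgs bundles and higher Teichm\"uller components}, Invent. Math. 218 (2019).

\bibitem[BCG]{BCG} S.~Bradlow, B.~Collier, O.~Garc\'{\i}a-Prada, P.~Gothen, and A.~Oliveira, \emph{A general Cayley correspondence and higher rank Teichm\"uller spaces}, Ann. of Math. 200 (2024).

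\bibitem[FG]{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[GSV]{GSV} M.~Gekhtman, M.~Shapiro, and A.~Vainshtein, \emph{The number of connected components in the double Bruhat cells for nonsimply-laced groups}, arXiv:math/0104036.

\bibitem[G]{G} W.~Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988).

\bibitem[GLW]{GLW} O.~Guichard, F.~Labourie, and A.~Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem[GRW]{GRW} O.~Guichard, E.~Rogozinnikov, and A.~Wienhard, \emph{Parametrizing spaces of positive representations}, preprint (2022).

\bibitem[GW]{GW} O.~Guichard and A.~Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. 239 (2025).

\bibitem[GLT]{GLT} R.~Guralnick, M.~Larsen, and P.~H.~Tiep, \emph{Character levels and character bounds. II}, arXiv:1904.08070.

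\bibitem[GM]{GM} R.~Guralnick and G.~Malle, \emph{Simple groups admit Beauville structures}, J. London Math. Soc. 85 (2012); arXiv:1009.6183.

\bibitem[H]{H} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem[KP]{KP} I.~Kim and P.~Pansu, \emph{Density of Zariski density for surface groups}, Duke Math. J. 163 (2014).

\bibitem[KW]{KW} I.~Kim and X.~Wan, \emph{Topological components of surface group representations and signature}, arXiv:2508.05000.

\bibitem[KSZ]{KSZ} G.~Kydonakis, H.~Sun, and L.~Zhao, \emph{Topological invariants of parabolic $G$-Higgs bundles}, Math. Z. 297 (2021).

\bibitem[LS]{LS} M.~Liebeck and A.~Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).

\bibitem[Me]{Me} A.~Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.

\bibitem[Mo]{Mo} G.~Mondello, \emph{Topology of representation spaces of surface groups in $PSL_2(\RR)$ with assigned boundary monodromy and nonzero Euler number}, Pure Appl. Math. Q. 12 (2016).

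\bibitem[RY]{RY} I.~Ryu and T.~Yang, \emph{Connected components of the space of type-preserving representations}, preprint (2025).

\bibitem[S]{S} A.~Seven, \emph{Orbits of groups generated by transvections over $\FF_2$}, J. Algebraic Combin. 21 (2005); arXiv:math/0303098.

\bibitem[SSV]{SSV} B.~Shapiro, M.~Shapiro, and A.~Vainshtein, \emph{Connected components in the intersection of two open opposite Schubert cells in $SL_n(\RR)/B$}, Int. Math. Res. Not. (1997).

\bibitem[SSVZ]{SSVZ} B.~Shapiro, M.~Shapiro, A.~Vainshtein, and A.~Zelevinsky, \emph{Simply-laced Coxeter groups and groups generated by symplectic transvections}, Michigan Math. J. 48 (2000).

\bibitem[TT]{TT} N.~Tholozan and J.~Toulisse, \emph{Compact connected components in relative character varieties of punctured spheres}, arXiv:1811.01603.

\bibitem[W]{W} M.~Wiggerman, \emph{The fundamental group of a real flag manifold}, Indag. Math. 9 (1998).

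\bibitem[Z]{Z} A.~Zelevinsky, \emph{Connected components of real double Bruhat cells}, Int. Math. Res. Not. (2000).

\end{thebibliography}

\end{document}
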